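# Orbit closures, joinings and the Ellis semigroup of non-Pisot substitutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the shift of a primitive substitution whose Perron eigenvalue is neither a Pisot nor a Salem number. We prove that, up to shifts, all but finitely many ergodic self-joinings of $X$ are relatively independent over the maximal equicontinuous factor. If $X$ is weakly mixing, a pair of points has dense orbit in $X\times X$ exactly when an explicit discrepancy is unbounded, and each point has only finitely many orbits of exceptional partners. The structure group of the Ellis semigroup is then virtually cyclic, and $X$ is topologically mixing. We also prove Sarnak's conjecture for the whole class.

## 1. Introduction

Let $\theta$ be a primitive substitution on $d$ letters, $(X,T)$ its two-sided shift, and $m$ the unique invariant probability measure. Let $M_{ab}$ be the number of occurrences of $b$ in $\theta(a)$, and let $\lambda$ be the Perron eigenvalue of $M$. Throughout we assume:

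**(H)** $\lambda$ has a Galois conjugate $\beta\ne\lambda$ with $|\beta|>1$.

Equivalently, $\lambda$ is neither Pisot (integers included) nor Salem. If the characteristic polynomial of $M$ is irreducible, (H) just says that the second eigenvalue has modulus greater than one.

The Ellis semigroup $E(X)$ is the closure of $\{T^n\}$ in $X^X$. Its kernel is a Rees matrix semigroup $M[G;I,\Lambda;A]$. Here $G=uE(X)u$ for a minimal idempotent $u$, and $I$ and $\Lambda$ index the minimal right and left ideals. Finding $G$ requires knowing how different orbits of $X$ can be correlated, and that is the problem we solve.

### Previous results

*Ellis semigroups.* Kellendonk and Yassawi described $E(X)$ for bijective substitutions [KY1], going beyond Staynova [St], and recently for quasi-bijective ones [KY2]. These have constant length, and the method uses their finite fibres over an odometer. Kellendonk [Ke] studies the size of $G$ for non-tame systems. I know of no description of $G$ under (H).

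*Product orbits and joinings.* Del Junco [dJ] described the product orbits of Chacon's shift. King [Ki] constructed a *doubly minimal* shift, one in which any two points from different orbits have dense product orbit. Minimal self-joinings are known for Chacon's map [dJRS], bounded rank-one constructions that are mildly mixing [Ry], linearly recurrent three-interval exchanges [FHZ], and some two-letter examples [So]. Rank one and mild mixing do not suffice in general [CR].

*Topological mixing.* Kenyon, Sadun and Solomyak [KSS] proved that weak mixing implies topological mixing for substitutions on **two letters** whose second eigenvalue has modulus greater than one. Their method does not extend to larger alphabets. Without an eigenvalue hypothesis the implication is false [DK].

*Sarnak's conjecture.* It is known for constant length [Mü] and for special non-constant-length examples such as [DMS]. Its logarithmically averaged form holds for all primitive substitutions by [FH].

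### New results

Let $\tau:\mathbb Q(\lambda)\to\mathbb C$ be the embedding with $\tau(\lambda)=\beta$. Choose a positive vector $\ell\in\mathbb Q(\lambda)^d$ with $M\ell=\lambda\ell$. Put $\varphi(a)=\tau(\ell_a)\neq0$ and extend $\varphi$ additively to words, so that $\varphi(\theta w)=\beta\varphi(w)$. For $x\in X$ define $\Phi_x:\mathbb Z\to\mathbb C$ by
$$\Phi_x(0)=0,\qquad \Phi_x(k+1)-\Phi_x(k)=\varphi(x_k).$$
Put $\gamma=\log|\beta|/\log\lambda\in(0,1)$, and write
$$x\approx y\quad\text{if}\quad \Phi_x(k)-\Phi_y(k)=o(|k|^\gamma)\ \text{ as }|k|\to\infty .$$
The classes of $\approx$ are unions of orbits. Let $K$ be the supremum of the number of orbits in a class. Lemma 2 shows that $K<\infty$.

**Theorem A (orbit closures).** *Suppose $X$ is weakly mixing.*

1. *The orbit of $(x,y)$ fails to be dense in $X\times X$ if and only if $\Phi_x-\Phi_y$ is bounded. For every $x$, the points $y$ with this property form at most $K$ orbits.*
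2. *Every proper closed invariant subset of $X\times X$ has fibres of bounded finite cardinality.*
3. *$X$ is topologically mixing.*

Let $\pi:X\to Y$ be the maximal equicontinuous factor. All measurable eigenfunctions of $X$ have continuous versions [Ho], so $Y$ is also the Kronecker factor. Write $m=\int_Y m_z\,dz$.

**Theorem B (joinings).** *Call an ergodic self-joining of $X$ exceptional if it is not of the form $\int_Y m_z\times m_{z+c}\,dz$ with $c\in Y$. Up to the maps $\mathrm{id}\times T^t$, there are at most $K$ exceptional joinings. Each is at most $K$-to-one over each coordinate.*

In the weakly mixing case this describes every ergodic self-joining other than $m\times m$. In particular, the powers of $T$ then have finite index in its measurable centraliser.

**Theorem C (Ellis semigroup).**

1. *If $Y$ is infinite, then $uX$ meets each fibre of $\pi$ in at most $K$ points. There is an exact sequence $1\to G^{fib}\to G\to Y\to 0$ with $G^{fib}\le \mathrm{Sym}(K)^{Y/\mathbb Z}$.*
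2. *If $Y$ is finite, then $uX$ consists of at most $K$ orbits, and the central subgroup $\{T^nu\}\cong\mathbb Z$ has index at most $K!$ in $G$. Every minimal left ideal is conjugate to a minimal subshift, and $|I|=\mathfrak c$.*
3. *If $X$ is weakly mixing, then moreover $|\Lambda|=2^{\mathfrak c}$.*

For bijective substitutions, $|G|=2^{\mathfrak c}$, $I$ is finite and $|\Lambda|=2$ [KY1]. The weakly mixing case therefore lies at the opposite extreme.

**Theorem D (Sarnak's conjecture).** *Let $\boldsymbol\mu$ be the Möbius function. For all $f\in C(X)$ and $x\in X$,*
$$\frac1N\sum_{n\le N}\boldsymbol\mu(n)f(T^nx)\to0 .$$

**Theorem E (examples).** *Let $k$ be a sufficiently large multiple of $5$. The substitution $a\mapsto a^{2k}b^k$, $b\mapsto a^kb^{2k+1}$ satisfies (H), is weakly mixing, and has $K=1$. Hence its shift is doubly minimal, has two-fold minimal self-joinings, and has $G=\mathbb Z$.*

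We do not treat Pisot or Salem $\lambda$, and we do not compute the sandwich matrix $A$.

### Method

We first show that the continuous parts of spectral measures are spread out at every small scale (§3). It follows that only a very sparse set of shifts can correlate with a given sequence (§4). If $x$ and $y$ stay correlated, the offsets between their substitution blocks form a walk confined to such a sparse set. That walk must be bounded, which bounds $\Phi_x-\Phi_y$ (§5).

The contraction of twisted sums in Lemma 4 is due to Bufetov and Solomyak [BS]; see also [BMS]. Using the Subspace Theorem on lacunary sums, as in Lemma 5, is an idea of Corvaja and Zannier [CZ]. Lemma 7 is in the spirit of the fractal uncertainty principle of Dyatlov and Jin [DJ]. Discrepancy functions such as $\Phi_x$ are classical [Ad, KSS].

### Conventions

Write $e(\omega)=e^{2\pi i\omega}$, let $\|\omega\|$ be the distance to $\mathbb Z$, and put $h_n=(|\theta^n(a)|)_a$. A *cylinder function* depends on finitely many coordinates. For $f\in L^2(m)$, $f_{\rm d}$ is the projection of $f$ onto the closed span of the eigenfunctions. Constants $C,c>0$ may change from line to line.

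We use three standard facts [Qu, DHS].

* **(F1)** $\lambda^{-n}h_n$ converges to a positive multiple of $\ell$. Every $x\in X$ is a shift of $\theta^n(x')$ for some $x'\in X$. This cuts $x$ into *$n$-blocks* $\theta^n(a)$.
* **(F2)** Every legal word of length $N$ occurs in every legal word of length at least $CN$.
* **(F3)** A legal word of length at most $\lambda^N$ is a concatenation of words $\theta^k(a)$ with $0\le k\le N$, at most $C$ for each $k$. Consequently $|\varphi(w)|\le C|w|^\gamma$ for legal $w$.

## 2. The discrepancy almost determines the point

**Lemma 1.** *There are $C_1\ge1$ and $c_1>0$ such that for all $x\in X$ and integers $t\neq0$,*
$$\max_{0\le k\le C_1|t|}|\Phi_{T^tx}(k)-\Phi_x(k)|\ge c_1|t|^\gamma .$$

*Proof.* By symmetry assume $t>0$. The difference equals $\varphi(x_{[k,k+t)})-\varphi(x_{[0,t)})$. Let $A$ be large, fix a letter $a$, and choose $n$ with $At\le\lambda^n<\lambda At$. By (F2) there is $C_1=C_1(A)$ such that $w=\theta^n(a)$ and $w'=\theta^{n+1}(a)$ both occur in $x_{[0,C_1t)}$.

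Suppose the maximum is less than $t^\gamma/A$. Cut $w$ and $w'$ into $O(A)$ pieces of length $t$ and a remainder. With $v=\varphi(x_{[0,t)})/t$, (F3) gives
$$\varphi(w)=|w|v+O(t^\gamma),\qquad \varphi(w')=|w'|v+O(t^\gamma),$$
with constants independent of $A$. Eliminating $v$,
$$|\varphi(a)|\,|\beta|^n\,\big|\beta-|w'|/|w|\big|=O(t^\gamma).$$
But $|w'|/|w|\to\lambda\neq\beta$ as $n\to\infty$, and $|\beta|^n\ge A^\gamma t^\gamma$. This is a contradiction for large $A$. ∎

**Lemma 2.** (i) *Suppose $x\approx y$, and there are $N_n\to\infty$ and integers $t_n$ with $C_1|t_n|\le N_n$ and $y_i=x_{i+t_n}$ for $|i|\le N_n$. Then $y$ lies in the orbit of $x$.*

(ii) *$K<\infty$.*

*Proof.* (i) If $|t_n|\to\infty$, Lemma 1 contradicts $x\approx y$. So $t_n=t$ along a subsequence, and $y=T^tx$.

(ii) By (F2), a single word of length at most $CN$ contains all legal words of length $4N+1$. Fix an integer $K'\ge CC_1$ and take $K'+1$ equivalent points. The central words on $[-2N,2N]$ of two of them occur in that word at positions differing by at most $CN/K'\le N/C_1$. The same pair arises for infinitely many $N$, so (i) applies to it. ∎

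## 3. Spectral measures are uniformly diffuse

Call a finite measure $\sigma$ on $\mathbb T=\mathbb R/\mathbb Z$ *uniformly diffuse* if for every $\varepsilon>0$ there is $\kappa>0$ such that
$$\sigma(\Omega+[-\kappa r,\kappa r])\le\varepsilon$$
for every $0<r\le\kappa$ and every $r$-separated set $\Omega\subset\mathbb T$.

**Proposition 3.** *Let $\sigma$ be the spectral measure of a cylinder function $f$. Its continuous part $\sigma'$ is uniformly diffuse.*

Passing to a higher block presentation [Qu, §5.4] or to a power of $\theta$ preserves (H). So in this section we may assume two things:

* $f$ depends only on $x_0$;
* there is a word $v$, with first letter $a_0$, such that $va_0$ occurs in every $\theta(a)$.

Put $t_n=|\theta^n(v)|$. Let $P(z)=\sum P_iz^i$ be the characteristic polynomial of $M$, so that $\sum_i P_it_{n+i}=0$. Put $\delta=1/(4\sum|P_i|)$, and define
$$b_\omega[n,N)=\#\{k\in\mathbb Z:\ n\le k<N,\ \|\omega t_k\|>\delta\}.$$

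**Lemma 4.** *There are $C,c_0>0$ with the following property. Let $n\le N$, and let $E\subset\mathbb T$ be a Borel set on which $b_\omega[n,N)\ge j$. Suppose that any two points of $E$ at distance at most $\lambda^{-n}$ are at distance at most $\lambda^{-N}$. Then $\sigma(E)\le Ce^{-c_0j}$.*

*Proof.* For a word $w$ put $S_w(\omega)=\sum_kf(w_k)e(-k\omega)$, and let
$$F_k(\omega)=\max_a|S_{\theta^k(a)}(\omega)|/\ell_a .$$
Cutting $\theta^{k+1}(a)$ into $k$-blocks gives $F_{k+1}\le\lambda F_k$. Two of these blocks are copies of $\theta^k(a_0)$ at distance $t_k$. If $\|\omega t_k\|>\delta$, then $|1+e(\omega t_k)|\le2\cos\pi\delta$, and so $F_{k+1}\le\lambda e^{-c}F_k$. Here $c>0$ is fixed, and we may assume $e^c\le\sqrt\lambda$.

For $\omega\in E$ and $n\le k\le N$ we have $b_\omega[n,k)\ge j-(N-k)$. By (F3), every legal word $w$ of length $H=\lceil\lambda^N/6\rceil$ therefore satisfies
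$$\lambda^{-N}|S_w(\omega)|\le C\lambda^{-N}\sum_{k\le N}F_k(\omega)\le Ce^{-cj}\lambda^{-n}\sum_{k\le n}F_k(\omega).$$
Since $|\sum_{0\le k<H}e(k\xi)|\ge H/2$ for $|\xi|\le\lambda^{-N}$, the spectral theorem gives
$$\sigma(\omega+[-\lambda^{-N},\lambda^{-N}])\le\frac4{H^2}\max_{|w|=H}|S_w(\omega)|^2\le Ce^{-2cj}\Big(\lambda^{-n}\sum_{k\le n}F_k(\omega)\Big)^2. \tag{1}$$

Let $\Omega\subset E$ be a maximal set with pairwise distances greater than $\lambda^{-n}$. By hypothesis, the intervals in (1) with $\omega\in\Omega$ cover $E$. The large sieve inequality
$$\sum_{\omega\in\Omega}\Big|\sum_{0\le i<h}a_ie(i\omega)\Big|^2\le(h+\lambda^n)\sum_i|a_i|^2$$
gives $\sum_\Omega F_k^2\le C\lambda^{n+k}$ for $k\le n$. Sum (1) over $\Omega$ and apply Minkowski's inequality. ∎

Next we need a lower bound for $b_\omega$ that exceeds every constant multiple of a logarithm. We use Evertse's theorem on sums of $S$-units [Ev, Theorem 2], with $S$ consisting of the infinite places and the primes dividing $\lambda$. The special case we need is the following.

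> **Evertse's inequality.** For all $r\ge0$ and $\varepsilon>0$ there is $c>0$ with this property. Let $x_i=y_i\lambda^{n_i}$ for $0\le i\le r$, where $n_i\ge0$ and the $y_i$ are algebraic integers of $\mathbb Q(\lambda)$. Suppose no nonempty subsum of $\sum x_i$ vanishes. Let $\mathsf H$ be the largest modulus of a conjugate of an $x_i$. Then
> $$\Big|\tau\Big(\sum x_i\Big)\Big|\ \prod_i|\mathrm{Norm}(y_i)|\ \ge\ c\,\mathsf H^{-\varepsilon}\max_i|\tau(x_i)|.$$

**Lemma 5.** *For every $B>0$ there is $L_0$ such that, if $L\ge L_0$, $k\ge L^2$ and $\lambda^{-k}<\|\omega-\omega'\|\le\lambda^{1-k}$, then*
$$b_\omega[k,k+L)+b_{\omega'}[k,k+L)>B\log L .$$

*Proof.* Let $\xi$ be the representative of $\omega-\omega'$ of least modulus. Write $\xi t_n=p_n+\epsilon_n$ with $p_n\in\mathbb Z$ and $|\epsilon_n|\le\frac12$. Factor $P(z)=(z-\lambda)Q(z)$, where $Q=\sum Q_iz^i$ has coefficients in $\mathbb Z[\lambda]$.

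The recurrence for $t_n$ gives $\sum_iQ_it_{n+i}=\alpha\lambda^n$ for some $\alpha\in\mathbb Z[\lambda]$. Moreover $\alpha=Q(\lambda)\lim t_n/\lambda^n\ne0$, because $\lambda$ is a simple root of $P$. Put
$$z_j=\sum_iQ_i\,p_{k+j+i}\in\mathbb Z[\lambda].$$
For every embedding $\iota$ of $\mathbb Q(\lambda)$ we have $\iota(z_j)=\xi\,\iota(\alpha)\iota(\lambda)^{k+j}+O(1)$. Since $|\beta|<\lambda$ and $k\ge L^2$, for large $L$ and $\sqrt L\le j\le L$ this yields
$$|z_j|\ge c\lambda^j,\qquad|\iota(z_j)|\le C\lambda^j,\qquad|\tau(z_j)|\le C. \tag{2}$$

Also $z_{j+1}=\lambda z_j+d_j$, where
$$d_j=\sum_iP_i\,p_{k+j+i}=-\sum_iP_i\,\epsilon_{k+j+i}$$
is a bounded integer. By the choice of $\delta$, it vanishes unless one of the times $k+j,\dots,k+j+d$ is counted by $b_\omega$ or $b_{\omega'}$. Suppose the conclusion fails. Then at most $(d+1)B\log L$ of the $d_j$ with $0\le j<L-d$ are nonzero.

Let $g=[\mathbb Q(\lambda):\mathbb Q]$, and fix an integer $A$ with $\gamma(A/2-1)>2g$. For large $L$, the range $[\sqrt L,L-d)$ contains at least $\log L/(3\log A)$ disjoint intervals of the form $[n,An)$. One of them contains at most $3(d+1)B\log A$ nonzero $d_j$. This bound is independent of $L$. For that interval,
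$$z_{An}=\lambda^{(A-1)n}z_n+\sum_{n\le j<An}d_j\lambda^{An-1-j}.$$

By (2) the first term has modulus at least $c\lambda^{An}$. The moduli of the other terms sum to $O(\lambda^{(A-1)n})$. So for large $L$ no vanishing subsum contains the first term. Delete a maximal vanishing subsum. What remains has a bounded number of terms, includes the first term, and has no vanishing subsum.

By (2), $1\le|\mathrm{Norm}(z_n)|\le C\lambda^{gn}$, and hence also $|\tau(z_n)|\ge c\lambda^{-gn}$. Furthermore $\mathsf H\le C\lambda^{An}$. Evertse's inequality with $\varepsilon=\gamma/2$ gives
$$|\tau(z_{An})|\ \ge\ c_B\,\lambda^{(\gamma(A-1)-2g-\gamma A/2)\,n}.$$
The exponent is positive and $n\ge\sqrt L$. For large $L$ this contradicts (2). ∎

**Lemma 6.** *For all $j$ and $\varepsilon>0$ there is $L$ such that $\sigma'\{\omega: b_\omega[N-L,N)<j\}\le\varepsilon$ for all large $N$.*

*Proof.* **Step 1.** Fix $B_1,B_2>0$. We claim that for large $L$ and integers $a\ge n_0\ge L^2$,
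$$\sigma\{\omega:\ b_\omega[a,a+L)\le B_1\log L,\ \ b_\omega[n_0,a)\ge B_2\log L\}\le C(a-n_0)L^{-c_0B_2}. \tag{3}$$
For $n\in[n_0,a)$, let $E_n$ be the part of this set on which $b_\omega[n,a)=\lceil B_2\log L\rceil$. These parts cover the set.

Suppose two points of $E_n$ have distance in $(\lambda^{-a},\lambda^{-n}]$. Then their distance lies in $(\lambda^{-k},\lambda^{1-k}]$ for some $n<k\le a$. Both points satisfy $b_\omega[k,k+L)\le(B_1+B_2+1)\log L$, contradicting Lemma 5. So Lemma 4 applies to $E_n$ with $N=a$, and (3) follows.

**Step 2.** Put $B=8/c_0$ and $L(a)=\lfloor a^{1/4}\rfloor$. Call the integer $a$ *quiet* for $\omega$ if
$$b_\omega[a,a+L(a))\le B\log a .$$
We show that $\sigma'$-almost every $\omega$ has only finitely many quiet integers.

Apply (3) with $L=L(a)$, $n_0=\lceil\sqrt a\rceil$, $B_1=5B$ and $B_2=2B$. The bound is $O(a^{-3})$. By Borel–Cantelli, for almost every $\omega$, all sufficiently large quiet $a$ satisfy $b_\omega[\sqrt a,a)\le\frac B2\log a$. For such $a$, every integer in $[\sqrt a,a/2]$ is quiet too.

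Suppose such an $\omega$ has infinitely many quiet integers. Given a large $a'$, let $a$ be the least quiet integer with $a\ge2a'$. Then $a\le a'^2$, since otherwise $\lfloor a/2\rfloor$ would be a smaller choice. So $a'$ is quiet. Thus all large integers are quiet for $\omega$.

For each $a_1$, the set of $\omega$ for which all $a\ge a_1$ are quiet is finite: by Lemma 5 with $L=L(k)$, distinct points of this set cannot be arbitrarily close. The union of these sets is countable, hence $\sigma'$-null. This proves the claim. In particular,
$$\sigma'\{\omega: a\text{ is quiet}\}\to0\qquad(a\to\infty). \tag{4}$$

**Step 3.** Let $L$ be large, with $B\log L\ge j$. Put $L_i=L^{2^i}$ and
$$V_i=\{\omega: b_\omega[N-L_i,N)\le B\log L_i\}.$$
For large $N$, let $s$ be least with $L_s\ge N^{1/3}$. Then $L_s<N^{2/3}\le N/2$.

For $i<s$, apply (3) with $L_i$ in place of $L$, $a=N-L_i$, $n_0=N-L_i^2$ and $B_1=B_2=B$. This gives $\sigma(V_i\setminus V_{i+1})\le CL_i^{-6}$. On $V_s$ the integer $N-L_s$ is quiet. By (4),
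$$\limsup_{N\to\infty}\sigma'(V_0)\le C\sum_{i\ge0}L_i^{-6},$$
which is less than $\varepsilon$ for large $L$. ∎

*Proof of Proposition 3.* Choose $j$ so that the bound in Lemma 4 is at most $\varepsilon/2$. Take $L$ from Lemma 6 for $j$ and $\varepsilon/2$, and put $\kappa=\lambda^{-L-1}/4$. For small $r$, choose $n$ with $\lambda^{-n}\le r/2<\lambda^{1-n}$, and put $N=n+L$.

Let $\Omega$ be $r$-separated. Two points of $\Omega+[-\kappa r,\kappa r]$ are at distance either at most $\lambda^{-N}$ or more than $\lambda^{-n}$. Lemma 4 bounds the measure of the part where $b_\omega[n,N)\ge j$, and Lemma 6 bounds the rest. The total is at most $\varepsilon$ for all sufficiently small $r$. Decreasing $\kappa$ finishes the proof. ∎

## 4. Large correlations are rare

A *dyadic interval* is an interval $[2^i,2^{i+1})$ with $i\in\mathbb Z$.

**Lemma 7.** *Let $\sigma$ be uniformly diffuse and $\varepsilon>0$. There are $C,J$ with the following property. Let $S\subset\mathbb Z$ be finite, and let $|c_s|=1$ for $s\in S$. Suppose that*

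* *every convex combination of the functions $c_se(s\omega)$ has $L^2(\sigma)$-norm at least $\varepsilon$;*
* *the positive differences of elements of $S$ meet at most $\Delta\ge1$ dyadic intervals.*

*Then $|S|\le(C\Delta)^J$.*

*Proof.* We may assume $\sigma(\mathbb T)\le1$ and $\varepsilon\le1$. Take $\kappa<\frac12$ from uniform diffuseness for $\varepsilon^2/4$, and put $\eta=\kappa\varepsilon/9$. For nonempty $S'\subset S$, let $\rho(S')\in[\varepsilon,1]$ be the least norm of a convex combination indexed by $S'$.

We claim that if $|S|\ge40\Delta/\eta$, there is $S'\subset S$ with
$$|S'|\ge\frac{\eta|S|}{20\Delta},\qquad \rho(S')^2\ge\rho(S)^2+\frac{\eta^2\varepsilon^2}8. \tag{5}$$
Subsets inherit the hypotheses, and (5) can be iterated at most $8/(\eta\varepsilon)^2$ times. So the claim proves the lemma.

*Two large clusters.* Some dyadic interval $[2^i,2^{i+1})$ contains $|s-s'|$ for at least $|S|^2/(2\Delta)$ ordered pairs. Partition $\mathbb R$ into intervals of length $\eta2^i$, and call two of them linked if such a pair has one point in each. Each interval is linked to at most $5/\eta$ others.

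Let $n_*$ be the largest value of $\min(|S\cap I|,|S\cap I'|)$ over linked $I,I'$. The number of our pairs is at most
$$\sum_{(I,I')\text{ linked}}n_*\big(|S\cap I|+|S\cap I'|\big)\le10n_*|S|/\eta .$$
Hence $n_*\ge\eta|S|/(20\Delta)\ge2$, and in particular $\eta2^i\ge1$. We obtain subsets $S_1,S_2$ of size at least $n_*$ and points $s_k\in S_k$ such that $t=|s_1-s_2|\ge1/\eta$ and $\operatorname{diam}S_k\le\eta t$.

*Their minimisers are far apart.* Let $G_k$ attain $\rho(S_k)$, and write $G_k(\omega)=e(s_k\omega)A_k(\omega)$. Then $|A_k|\le1$ and $|A_k'|\le2\pi\eta t$. Put $r=1/(2t)\le\kappa$ and
$$E=\{\omega:\ |G_1(\omega)|\ge\varepsilon/2,\ \ |G_1(\omega)-G_2(\omega)|\le\eta\}.$$
If $\omega,\omega'\in E$ and $\|\omega-\omega'\|\le r$, the triangle inequality gives
$$\tfrac\varepsilon2\cdot4t\|\omega-\omega'\|\le|A_1(\omega)|\,|e(t\omega)-e(t\omega')|\le2\eta+2\pi\eta<9\eta .$$
So $\|\omega-\omega'\|\le\kappa r$. Thus $E$ lies within $\kappa r$ of a maximal $r$-separated subset of itself, and $\sigma(E)\le\varepsilon^2/4$.

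It follows that
$$\varepsilon^2\le\|G_1\|_2^2\le\varepsilon^2/4+\varepsilon^2/4+\sigma\{|G_1-G_2|>\eta\},$$
so $\|G_1-G_2\|_2^2\ge\eta^2\varepsilon^2/2$. By the parallelogram law,
$$\rho(S)^2\le\big\|\tfrac12(G_1+G_2)\big\|_2^2\le\max_k\rho(S_k)^2-\eta^2\varepsilon^2/8 .$$
This is (5). ∎

**Lemma 8.** *For $h\in\mathbb R^d$ and $R\ge2$, the nonzero numbers $|\langle w,h\rangle|$ with $w\in\mathbb Z^d$ and $|w|_\infty\le R$ meet at most $C_d\log R$ dyadic intervals.*

*Proof.* Otherwise there are vectors $w_0,\dots,w_d$ for which these numbers are nonzero and decrease by successive factors greater than $d\cdot d!\,R^d$. By Cramer's rule there is a nontrivial integer relation $\sum a_iw_i=0$ with $|a_i|\le d!\,R^d$. In $\sum a_i\langle w_i,h\rangle=0$, the first nonzero term is larger in modulus than all the others together. This is impossible. ∎

## 5. Correlation forces small discrepancy

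Fix integers $p,q\ge1$. Only Theorem D needs values other than $p=q=1$. For $x,y\in X$ put
$$D(k)=q\,\Phi_x(pk)-p\,\Phi_y(qk).$$

**Proposition 9.** *There is $C_*=C_*(\theta,p,q)$ with the following property. Let $f,g$ be cylinder functions and let $\varepsilon>C_*\|f_{\rm d}\|_2\|g\|_\infty$. Then there are $R_0,n_0$ such that the following holds for all $n\ge n_0$, with $H=\lfloor\lambda^n\rfloor$. If $x,y\in X$ and $\mathcal I$ is an interval of integers with*
$$\Big|\frac1H\sum_{j=0}^{H-1}f(T^{p(k+j)}x)\,g(T^{q(k+j)}y)\Big|\ge\varepsilon\qquad\text{for all }k\in \mathcal I, \tag{6}$$
*then $|D(k)-D(k')|\le R_0|\beta|^n$ for all $k,k'\in \mathcal I$.*

*Proof.* We may assume that $\mathcal I$ is finite and $g\neq0$. Take $n$ so large that all $n$-blocks have length at least $q$, and that $f,g$ depend only on coordinates in $[-\lambda^n,\lambda^n]$. Cut $x$ and $y$ into $n$-blocks.

**Step 1: the walk of offsets.** Let $k_1<k_2<\cdots$ be the times $k\in\mathcal I$ for which $qk$ is among the first $q$ positions of a block of $y$. They divide $\mathcal I$ into pieces of length $O(\lambda^n)$. On each piece $D$ varies by $O(|\beta|^n)$, by (F3). So it suffices to bound $D(k_i)-D(k_1)$.

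Let $r_i$ be the position of $pk_i$ within its block of $x$. Let $v_i\in\mathbb Z^d$ count, by letter, the blocks of $x$ from the one containing $pk_1$ up to, but excluding, the one containing $pk_i$. Define $r_i'$ and $v_i'$ in the same way for $y$ and $qk_i$; note that $0\le r_i'<q$.

Put $w_i=qv_i-pv_i'$ and $s_i=\langle w_i,h_n\rangle$. We have $p(k_i-k_1)=\langle v_i,h_n\rangle+r_i-r_1$, and similarly for $y$. Therefore
$$s_i=p(r_i'-r_1')-q(r_i-r_1),\qquad |w_{i+1}-w_i|_\infty\le C, \tag{7}$$
$$D(k_i)-D(k_1)=\beta^n\langle w_i,\varphi\rangle+O(|\beta|^n), \tag{8}$$
where the pairing is bilinear.

**Step 2: indices of one type.** Choose an integer $A=A(\theta,p,q)$ such that, for all $n$,
$$A\min_ah_n(a)\ge\max_ah_n(a)+(p+q+1)\lambda^n .$$
The *type* of $i$ consists of $r_i'$, the letters of the $2A+1$ blocks of $x$ centred at the one containing $pk_i$, and the corresponding $2A+1$ letters for $y$. The number of types is bounded independently of $n$.

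Fix a type, and let $S$ be the set of values $r_i$ for indices of that type. The sequence $g_j=g(T^{q(k_i+j)}y)$, $0\le j<H$, is the same for all these indices. Put $z=T^{pk_i-r_i}x$ for one of them. Then for every index of this type and $0\le j<H$,
$$f(T^{p(k_i+j)}x)=f(T^{r_i+pj}z).$$

By (6) there are unimodular $c_r$, $r\in S$, such that $c_rH^{-1}\sum_jf(T^{r+pj}z)g_j$ is real and at least $\varepsilon$. Let $\psi$ be any convex combination of the functions $c_r\,f\circ T^r$. By Cauchy–Schwarz,
$$\sum_{j=0}^{H-1}|\psi(T^{pj}z)|^2\ge H\varepsilon^2/\|g\|_\infty^2 .$$
The left side depends only on the word formed by the $2A+1$ blocks of $x$. By (F2) this word occurs in every legal word of length $C\lambda^n$. So the sum of $|\psi|^2$ along every orbit segment of that length satisfies the same lower bound. Integrating gives
$$\|\psi\|_2\ge\frac{\varepsilon}{C_*\|g\|_\infty},$$
where $C_*$ depends only on $\theta,p,q$. This defines $C_*$. Since $\|\psi_{\rm d}\|_2\le\|f_{\rm d}\|_2$,
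$$\|\psi-\psi_{\rm d}\|_2\ge\varepsilon':=\frac{\varepsilon}{C_*\|g\|_\infty}-\|f_{\rm d}\|_2>0 .$$
By the spectral theorem, $S$ satisfies the first hypothesis of Lemma 7, with $\varepsilon'$ and the uniformly diffuse measure $\sigma'$ of Proposition 3.

**Step 3: the offsets take boundedly many values.** Suppose the sequence $s_i$ takes at least $R\ge2$ values, and consider the first $R$ distinct ones. Each new value differs from an earlier one by $\langle w,h_n\rangle$ with $|w|_\infty\le C$. So any two of them differ by $\langle w,h_n\rangle$ for some $w$ with $|w|_\infty\le CR$.

Choose one index for each of these values. At least $cR$ of the chosen indices share a type. By (7) their $r_i$ are distinct and differ by numbers $\langle w,h_n/q\rangle$ with $|w|_\infty\le CR$. Lemmas 7 and 8 give
$$cR\le(C\log R)^J .$$
Hence $s_i$ takes at most $R_1$ values, where $R_1$ is independent of $n,x,y$ and $\mathcal I$.

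**Step 4: erasing loops.** View $(s_i)$ as a walk on at most $R_1$ vertices, and label its $i$-th step by $w_{i+1}-w_i$. The steps from $s_1$ to $s_i$ can be partitioned into one simple path and some simple cycles, each with at most $R_1$ steps.

The sum $w$ of the labels on a cycle satisfies $|w|_\infty\le CR_1$ and $\langle w,h_n\rangle=0$. Only finitely many $w$ satisfy the first condition. So for large $n$, (F1) forces $\langle w,\ell\rangle=0$. Applying $\tau$ gives $\langle w,\varphi\rangle=0$.

Thus only the simple path contributes to $\langle w_i,\varphi\rangle$, and $|\langle w_i,\varphi\rangle|\le CR_1$. Now (8) finishes the proof. ∎

If $\mu$ is a $T^p\times T^q$-invariant probability measure on $X\times X$, its marginals are at most $pm$ and $qm$, by unique ergodicity. Hence
$$\Big|\int F\otimes F'\,d\mu\Big|\le\sqrt{pq}\,\|F\|_2\|F'\|_2\qquad(F,F'\in L^2(m)). \tag{9}$$

**Corollary 10.** *Let $\mu$ be ergodic for $T^p\times T^q$. Suppose $\int F\otimes F'\,d\mu\ne0$ for some $F,F'\in L^2(m)$ with $F_{\rm d}=0$. Then $D(k)=o(|k|^\gamma)$ for $\mu$-almost every $(x,y)$.*

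*Proof.* Using (9), approximate first $F'$ by a cylinder function $g$, and then $F$ by a cylinder function $f$. We can arrange that, for some $\varepsilon$,
$$\Big|\int f\otimes g\,d\mu\Big|>\varepsilon>C_*\|f_{\rm d}\|_2\|g\|_\infty .$$
Let $(x,y)$ be generic for $\mu$ in both time directions. For each fixed $R$, (6) holds on $[-R\lambda^n,R\lambda^n]$ for all large $n$. So $|D|\le R_0\lambda^{\gamma n}$ on that interval, and
$$\limsup_{|k|\to\infty}|D(k)|/|k|^\gamma\le R_0(\lambda/R)^\gamma .$$
Since $R_0$ does not depend on $R$, we may let $R\to\infty$. ∎

## 6. Proofs of Theorems A–D

### Theorem A

Let $U,V$ be nonempty cylinder sets, and suppose the orbit of $(x,y)$ misses $U\times V$. Take $f=1_U-m(U)$ and $g=1_V$. By weak mixing, $f_{\rm d}=0$. Along the orbit,
$$f(T^kx)g(T^ky)=-m(U)\,1_V(T^ky).$$
By unique ergodicity, (6) holds on all of $\mathbb Z$ with $\varepsilon=m(U)m(V)/2$, once $n$ is large in terms of $U$ and $V$. Applying Proposition 9 with one such $n$ gives a constant $B(U,V)$ such that
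$$\text{the orbit of }(x,y)\text{ misses }U\times V\ \Longrightarrow\ \sup|\Phi_x-\Phi_y|\le B(U,V). \tag{10}$$

(1) By (10), a pair with non-dense orbit has $\Phi_x-\Phi_y$ bounded. Conversely, if $\sup|\Phi_x-\Phi_y|\le B$, then every pair in the orbit closure satisfies the bound $2B$. By Lemma 1, $(x,T^tx)$ does not satisfy it for large $t$, so the orbit is not dense. Finally, boundedness implies $x\approx y$, which gives the bound $K$.

(2) A proper closed invariant set $Z$ misses some $U\times V$. By (1) each fibre meets at most $K$ orbits. If $(x,y)$ and $(x,T^ty)$ both lie in $Z$, then (10) and Lemma 1 give $c_1|t|^\gamma\le2B(U,V)$. So each orbit contributes a bounded number of points.

(3) If $U\cap T^{-t}V=\emptyset$, then the orbit of $(x,T^tx)$ misses $U\times V$. Hence $c_1|t|^\gamma\le B(U,V)$, which holds for only finitely many $t$. ∎

### Theorem B

Let $\mu$ be an ergodic self-joining. Suppose first that $\int F\otimes F'\,d\mu=0$ whenever $F_{\rm d}=0$. Vectors with discrete and with continuous spectral measure are orthogonal, so
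$$\int F\otimes F'\,d\mu=\int F_{\rm d}\otimes F'_{\rm d}\,d\mu$$
for all $F,F'$. By ergodicity, $\pi(y)-\pi(x)$ is almost surely a constant $c$. Hence $\mu=\int m_z\times m_{z+c}\,dz$.

So an exceptional $\mu$ satisfies the hypothesis of Corollary 10, and
$$x\approx y\quad\text{for $\mu$-almost every }(x,y). \tag{11}$$

Take $K+1$ exceptional joinings $\mu_i$. For $m$-almost every $x$ there are points $y_i\approx x$ with $(x,y_i)$ generic for $\mu_i$. Two of them satisfy $y_j=T^ty_i$, and then $\mu_j=(\mathrm{id}\times T^t)_*\mu_i$. This bounds the number of classes.

An exceptional $\mu$ is not invariant under $\mathrm{id}\times T^t$ for any $t\ne0$. Otherwise, with $F$ as in Corollary 10, the conditional expectation of $F\otimes1$ on the second coordinate would be a nonzero $T^t$-invariant function with continuous spectral measure. So $(x,y)$ and $(x,T^ty)$ are never both generic for $\mu$. The same holds for $(x,y)$ and $(T^tx,y)$. The generic pairs with $x\approx y$ therefore form a set of full measure with at most $K$ points in each fibre. ∎

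### Theorem C

We use the standard fact that every tuple of points of $uX$ has minimal orbit closure [Au]. The group $G$ acts faithfully on $uX$ and commutes with $T$.

*Claim: for $z\in Y$, the set $uX\cap\pi^{-1}(z)$ meets at most $K$ orbits.*

Suppose it contains points $x_0,\dots,x_K$ from distinct orbits. Let $Z\subset X^{K+1}$ be the orbit closure of this tuple, and let $\nu$ be an ergodic measure on $Z$. For $i\ne j$, the projection $\nu_{ij}$ is carried by the minimal orbit closure of $(x_i,x_j)$. On that set the two coordinates have the same image in $Y$.

If $\nu_{ij}$ were not exceptional, it would equal $\int m_{z'}\times m_{z'}\,dz'$. The support of this measure contains the diagonal, so minimality would force $x_i=x_j$. Thus every $\nu_{ij}$ is exceptional.

By (11), a $\nu$-typical tuple has pairwise equivalent coordinates. Two of them satisfy a relation $x_j'=T^tx_i'$. By minimality this relation holds on all of $Z$, a contradiction. The claim follows.

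(1) If $Y$ is infinite, an orbit meets each fibre at most once, so $|uX\cap\pi^{-1}(z)|\le K$. The natural map $G\to E(Y)\cong Y$ is onto [KY1, §3]. An element of its kernel permutes each set $uX\cap\pi^{-1}(z)$, and is determined by these permutations for one $z$ in each orbit.

(2) If $Y$ is finite, every orbit meets every fibre. So $uX$ is the union of the distinct orbits of points $x_1,\dots,x_k$, with $k\le K$. The group $G$ permutes these orbits. Suppose $g\in G$ preserves each of them. After multiplying by a power of $T$ we may assume $gx_1=x_1$. We show that $g=u$.

Suppose $gx_i=T^tx_i$ with $t\neq0$. The minimal orbit closure $Z$ of $(x_1,x_i)$ then contains $\{x_1\}\times W$, where $W$ is the $T^t$-orbit closure of $x_i$. Finitely many shifts of $W$ cover $X$, so $W$ contains some $T^sx_1$. By minimality $Z$ is the graph of $T^s$, which is false. Thus $g=u$, and $G/\mathbb Z$ embeds in $\mathrm{Sym}(k)$.

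The map $f\mapsto(fx_1,\dots,fx_k)$ is continuous, equivariant and injective on $E(X)u$. So this minimal left ideal is conjugate to an infinite minimal subshift, and has cardinality $\mathfrak c$. It is a disjoint union of $|I|$ copies of the countable group $G$. Hence $|I|=\mathfrak c$.

(3) By weak mixing, the points with dense orbit form a dense $G_\delta$ in every $X^n$. Mycielski's theorem [My] then gives a Cantor set $\mathcal C\subset X$ in which every tuple of distinct points has dense orbit. By compactness, every map $\mathcal C\to X$ extends to an element of $E(X)$.

For $\mathcal B\subset\mathcal C$, choose $f_{\mathcal B}\in E(X)$ equal to $x_1$ on $\mathcal B$ and to $Tx_1$ on $\mathcal C\setminus\mathcal B$. The kernel element $uf_{\mathcal B}$ takes the same values on $\mathcal C$. Elements of one minimal left ideal are left multiples of each other, so they identify the same pairs of points. Different partitions $\{\mathcal B,\mathcal C\setminus\mathcal B\}$ therefore give different minimal left ideals. Hence $2^{\mathfrak c}\le|\Lambda|\le|X^X|=2^{\mathfrak c}$. ∎

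### Theorem D

We first show that $D(k)=o(|k|^\gamma)$ is impossible when $p\ne q$. Let $W(t)$ be the maximum of $|\varphi(w)|$ over legal words of length $t$. Then $W$ is Lipschitz. The number $W_*=\limsup W(t)/t^\gamma$ is finite by (F3), and positive because $\varphi(\theta^na)=\beta^n\varphi(a)$.

By (F2), a word attaining $W(pk)$ occurs in $x$ at a position $O(k)$. Moving its endpoints to multiples of $p$ changes its value by $O(1)$. So $D(k)=o(|k|^\gamma)$ implies
$$qW(pk)\le pW(qk)+o(k^\gamma).$$
Hence $qp^\gamma W_*\le pq^\gamma W_*$. By symmetry equality holds, and since $\gamma<1$ we get $p=q$.

Now let $p\neq q$. Corollary 10, applied in each coordinate, together with (9) shows that for $F\in C(X)$,
$$\Big|\int F\otimes\bar F\,d\mu\Big|\le\sqrt{pq}\,\|F_{\rm d}\|_2^2$$
for every ergodic $T^p\times T^q$-invariant $\mu$. By ergodic decomposition the same holds for every invariant $\mu$. Therefore, for every $x$,
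$$\limsup_N\Big|\frac1N\sum_{n\le N}F(T^{pn}x)\overline{F(T^{qn}x)}\Big|\le\sqrt{pq}\,\|F_{\rm d}\|_2^2. \tag{12}$$

We use the criterion of Bourgain, Sarnak and Ziegler [BSZ, Theorem 2]. Let $|a_n|\le1$ and let $\delta>0$ be small. Suppose $|\sum_{n\le N}a_{pn}\overline{a_{qn}}|\le\delta N$ for all distinct primes $p,q\le e^{1/\delta}$ and all large $N$. Then, for large $N$,
$$\Big|\sum_{n\le N}\boldsymbol\mu(n)a_n\Big|\le2N\sqrt{\delta\log(1/\delta)}.$$

Let $f\in C(X)$ with $|f|\le\frac12$. The function $f_{\rm d}$ is the conditional expectation of $f$ on $Y$, so it is also bounded by $\frac12$. Choose a trigonometric polynomial $h$ on $Y$ with $|h|\le\frac12$ and
$$\|f_{\rm d}-h\circ\pi\|_2^2<\delta e^{-1/\delta}.$$
By (12) the criterion applies to $a_n=(f-h\circ\pi)(T^nx)$. The sequence $h(\pi T^nx)$ is a finite linear combination of sequences $e(n\alpha)$, and $\sum_{n\le N}\boldsymbol\mu(n)e(n\alpha)=o(N)$ by Davenport's theorem. Letting $\delta\to0$ completes the proof. ∎

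## 7. Proof of Theorem E

The eigenvalues $\lambda,\beta=\frac12(4k+1\pm\sqrt{4k^2+1})$ are irrational conjugates, and $\beta=k+O(1)$. So (H) holds. In this section implied constants are absolute.

*Weak mixing.* Let $e(\alpha)$ be an eigenvalue. Its eigenfunction is continuous, and $\theta^n(aa)$ and $\theta^n(bb)$ are legal. So $\alpha h_n=v_n+\epsilon_n$ with $v_n\in\mathbb Z^2$ and $\epsilon_n\to0$. Eventually $\epsilon_{n+1}=M\epsilon_n$. Both eigenvalues of $M$ exceed $1$, so $\epsilon_n=0$ for large $n$.

It remains to see that the two entries of $h_n$ are coprime. Since $M$ is a $2\times2$ matrix, a prime dividing both entries of $h_n=M^nh_0$ also divides both entries of
$$h_2=\big(k(9k+1),\ k(9k+1)+4k+1\big).$$
Such a prime divides $4k+1$ and $9k+1$, so it is $5$. This is impossible when $5\mid k$. Hence $\alpha\in\mathbb Z$.

*$K=1$.* Normalise $\varphi(a)=1$, so that $\varphi(b)=-1+O(1/k)$. By induction, $1\le h_n(b)/h_n(a)\le1+1/k$. A prefix $w$ of an $n$-block satisfies
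$$|\varphi(w)|=O\Big(k\sum_{i<n}\beta^i\Big)=O(\beta^n).$$

Cut $x$ into $(n+1)$-blocks, and these into $n$-blocks. Measure time in units of $h_n(a)$ and height in units of $\beta^n$. Let $Z_x$ interpolate $\Phi_x$ linearly between the endpoints of the $n$-blocks. Then:

* $Z_x$ is within $O(1)$ of $\Phi_x$;
* $Z_x$ alternates between slopes $1$ and $-1+O(1/k)$, on intervals of length at least $k$;
* its local minima are exactly the endpoints of the $(n+1)$-blocks;
* the ascent after a minimum has length $2k$ in $\theta^{n+1}(a)$ and length $k$ in $\theta^{n+1}(b)$.

Suppose $x\approx y$. For each fixed $R$ and all large $n$ we have $|Z_x-Z_y|=O(1)$ on $[-R,R]$. For large $k$ it follows that, away from $\pm R$, each local extremum of one graph is within $O(1)$ of an extremum of the same kind of the other. The ascent lengths then show that $x$ and $y$ have the same sequence of $(n+1)$-blocks there, displaced by $O(1)$.

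For $R$ large in terms of $k$, this means that $y_i=x_{i+t_n}$ for $|i|\le Rh_n(a)/2$, with $t_n=O(h_n(a))$. Taking $R$ large enough, Lemma 2(i) shows that $y$ is in the orbit of $x$. So $K=1$, and Theorems A–C give the remaining assertions. ∎

## References

* [Ad] B. Adamczewski, *Symbolic discrepancy and self-similar dynamics*, Ann. Inst. Fourier 54 (2004).
* [Au] J. Auslander, *Minimal Flows and Their Extensions*, North-Holland, 1988.
* [BMS] A. Bufetov, J. Marshall-Maldonado, B. Solomyak, *Local spectral estimates and quantitative weak mixing for substitution $\mathbb Z$-actions*, arXiv:2403.12657.
* [BS] A. Bufetov, B. Solomyak, *On the modulus of continuity for spectral measures in substitution dynamics*, Adv. Math. 260 (2014).
* [BSZ] J. Bourgain, P. Sarnak, T. Ziegler, *Disjointness of Moebius from horocycle flows*, Dev. Math. 28, Springer, 2013.
* [CR] J. Chaika, D. Robertson, *A rank one mild mixing system without minimal self joinings*, arXiv:2411.08180.
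* [CZ] P. Corvaja, U. Zannier, *Some new applications of the Subspace Theorem*, Compositio Math. 131 (2002).
* [dJ] A. del Junco, *On minimal self-joinings in topological dynamics*, Ergodic Theory Dynam. Systems 7 (1987).
* [dJRS] A. del Junco, M. Rahe, L. Swanson, *Chacon's automorphism has minimal self-joinings*, J. Analyse Math. 37 (1980).
* [DHS] F. Durand, B. Host, C. Skau, *Substitutional dynamical systems, Bratteli diagrams and dimension groups*, Ergodic Theory Dynam. Systems 19 (1999).
* [DJ] S. Dyatlov, L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, Anal. PDE 11 (2018).
* [DK] F. M. Dekking, M. Keane, *Mixing properties of substitutions*, Z. Wahrsch. Verw. Gebiete 42 (1978).
* [DMS] M. Drmota, C. Müllner, L. Spiegelhofer, *Möbius orthogonality for the Zeckendorf sum-of-digits function*, Proc. Amer. Math. Soc. 146 (2018).
* [Ev] J.-H. Evertse, *On sums of $S$-units and linear recurrences*, Compositio Math. 53 (1984). Theorem 2 is restated in the appendix of C. Fuchs and S. Heintze, arXiv:2006.11074.
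* [FH] N. Frantzikinakis, B. Host, *The logarithmic Sarnak conjecture for ergodic weights*, Ann. of Math. 187 (2018).
* [FHZ] S. Ferenczi, C. Holton, L. Zamboni, *Joinings of three-interval exchange transformations*, Ergodic Theory Dynam. Systems 25 (2005).
* [Ho] B. Host, *Valeurs propres des systèmes dynamiques définis par des substitutions de longueur variable*, Ergodic Theory Dynam. Systems 6 (1986).
* [Ke] J. Kellendonk, *On non-tameness of the Ellis semigroup*, arXiv:2403.07480.
* [Ki] J. King, *A map with topological minimal self-joinings in the sense of del Junco*, Ergodic Theory Dynam. Systems 10 (1990).
* [KSS] R. Kenyon, L. Sadun, B. Solomyak, *Topological mixing for substitutions on two letters*, Ergodic Theory Dynam. Systems 25 (2005).
* [KY1] J. Kellendonk, R. Yassawi, *The Ellis semigroup of bijective substitutions*, arXiv:1908.05690.
* [KY2] J. Kellendonk, R. Yassawi, *When is the Ellis semigroup a complete conjugacy invariant?*, arXiv:2605.29125.
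* [Mü] C. Müllner, *Automatic sequences fulfill the Sarnak conjecture*, Duke Math. J. 166 (2017).
* [My] J. Mycielski, *Independent sets in topological algebras*, Fund. Math. 55 (1964).
* [Qu] M. Queffélec, *Substitution Dynamical Systems: Spectral Analysis*, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.
* [Ry] V. Ryzhikov, *Minimal self-joinings, bounded constructions, and weak closure of ergodic actions*, arXiv:1212.2602.
* [So] Y. Son, *Substitutions, tiling dynamical systems and minimal self-joinings*, arXiv:1402.5672.
* [St] P. Staynova, *The Ellis semigroup of a generalised Morse system*, arXiv:1711.10484.
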